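\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{ass}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathsf h}
\newcommand{\I}{\mathsf I}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Non-convex interface model in a random field]{Strict convexity of the surface tension for the $\nabla\phi$ interface model with non-convex potential in a random field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hydrodynamic limit of the $\nabla\phi$ interface model with non-convex potential was derived in \cite{DNV} under two hypotheses on the equilibrium states: the surface tension is strictly convex, and every tilt is carried by exactly one ergodic Gibbs measure. We study these states on $\Z^3$ in an i.i.d.\ Gaussian random field. We prove that, however weak the field is, the surface tension is strictly convex for every potential in the class of \cite{DNV} and at every temperature. As a consequence, an ergodic gradient Gibbs measure exists for every tilt.
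\end{abstract}

\section{Introduction}
The $\nabla\phi$ model describes an interface, or a scalar elastic displacement, by real heights $\phi(x)$ on a lattice. We consider it on $\Z^3$ in a quenched random field, with the formal Hamiltonian
\begin{equation}\label{ham}
H(\phi)=\sum_{x\in\Z^3}\sum_{i=1}^3V(\phi(x+e_i)-\phi(x))-\sum_{x\in\Z^3}\zeta(x)\phi(x).
\end{equation}
The $\zeta(x)$ are independent centered Gaussian variables of variance $\varepsilon^2$. The macroscopic theory is expressed through the surface tension $\sigma(u)$, the free energy per site at tilt $u$. If $\sigma$ is affine on a segment, then phases with different tilts coexist at the same stress, and the tilts in between may belong to no pure phase.

Our aim is to show that this never happens when $\varepsilon>0$. We make no convexity assumption on $V$ on bounded sets, and no assumption on the temperature, the tilt or the size of $\varepsilon$.

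For $\varepsilon=0$ and uniformly convex $V$, the surface tension is strictly convex and each tilt has a unique ergodic Gibbs measure, see \cite{FS,DGI,Sh}. Deuschel, Nishikawa and Vignaud \cite{DNV} take these properties as hypotheses in order to obtain the hydrodynamic limit for non-convex $V$. The hypotheses have been verified at high temperature \cite{CDM,CD}, and strict convexity is also known at low temperature for small tilts \cite{AKM,ABKM}. Uniqueness can fail \cite{BK}. Buchholz, Cotar and Schweiger \cite{BCS} recently treated a large non-convex class at all temperatures, at zero tilt. They list the existence of an ergodic Gibbs measure with a given non-zero tilt as a hard open problem.

For $\varepsilon>0$, three is the lowest dimension in which the model has covariant gradient Gibbs measures \cite{EK,CK12}. Cotar and K\"ulske \cite{CK12} constructed such measures with a prescribed mean tilt. For non-convex $V$ their construction leaves open whether the measure is a mixture of phases with other tilts. For uniformly convex $V$, uniqueness is proved in \cite{CK15} and the height fluctuations are studied in \cite{DHP}.

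The rounding of first order transitions by disorder was predicted by Imry and Ma \cite{IM} and proved for planar spin systems by Aizenman and Wehr \cite{AW}. The result closest to ours is that of Buchholz and Cotar \cite{BC}: in dimension two, bond disorder restores uniqueness at zero tilt for Gaussian mixture potentials. These arguments need the influence of a boundary condition to be of surface order. This fails for phases with different tilts, since a round droplet of one inside the other has an elastic energy of volume order.

We use laminates in place of droplets. Alternating two phases in layers of thickness $\lambda$ costs $C/\lambda$ per site. Suppose that each layer is displaced by an amount $A$ on patches of diameter $r$. This costs $(A/r)^2$ in elastic energy. If the signs follow the field, it gains $\varepsilon A(\lambda r^2)^{-1/2}$. The best net gain is of order $\varepsilon^2/\lambda$ \emph{for every $r$}, so that sufficiently many scales $r$ together beat the cost of the layers. The balance between interfacial and elastic energy is that of Kohn and M\"uller \cite{KM}, and equal contributions from all scales are familiar from optimal matching \cite{AKT}.

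The difficulty is that nothing is known about the two phases. They can be joined cheaply only along level sets of their difference, as in Sheffield's cluster swapping \cite{Sh}. These level sets may be very rough, and they depend on the same field that we want to exploit. We therefore keep the laminate fixed and change the field, without changing its law. The gain is then controlled by the amount of information needed to describe the laminate, and roughness of the layers only helps.

The paper is organized as follows. Section~\ref{s2} contains the definitions and the main result. In Section~\ref{s3} we construct the laminates, state the estimate for the change of the field, and bound their information content from below. Section~\ref{s4} derives the main result. The estimate for the change of the field, Theorem~\ref{change}, is proved in Section~\ref{s5}.

\section{Model and main result}\label{s2}
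\subsection{Model}
We fix $\varepsilon>0$ and write $P$ for the law of $\zeta$. The potentials are those of \cite[Assumption~2.1]{DNV}, normalized by $V(0)=0$.

\begin{ass}\label{pot}
We have $V=V_0+g$ with even functions $V_0,g\in C^2(\R)$ such that
\[
0<c_-\le V_0''\le c_+,\qquad |g'|+|g''|\le C_g .
\]
\end{ass}

\begin{example}
By \cite[Example~2.1]{DNV}, it is enough that $V\in C^2$ is even and that $V''$ lies between two positive constants outside a compact set. This covers the potentials of \cite{BK} and multi-well potentials with arbitrarily high barriers. The class is stable under multiplication by positive constants, so it contains all temperatures.
\end{example}

\subsection{Notations}
Bonds $b=(x,x+e_i)$ are positively oriented. We put $\nabla\phi(b)=\phi(x+e_i)-\phi(x)$, and $u_b=u_i$ for $u\in\R^3$. For a cube $Q$, let $Q^*$ be the set of bonds with at least one endpoint in $Q$. We write $\av f_Q$ for the sum of $f$ over $Q$, or over $Q^*$ if $f$ is defined on bonds, divided by $|Q|$.

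Let $\Lambda=\Lambda_N=\{1,\dots,N\}^3$. For random fields we set
\[
(f,f')=E\av{ff'}_\Lambda,\qquad \|f\|^2=(f,f).
\]
The symbols $\h(\cdot\,|\,\cdot)$ and $\I(\cdot\,;\cdot\,|\,\cdot)$ denote conditional differential entropy and conditional mutual information, both divided by $N^3$. We use their elementary properties freely, see \cite{CT}. Constants $c,C$ may depend on $c_\pm,C_g,\varepsilon$ and on the numbers $U,\rho$ of Theorem~\ref{main}.

\subsection{Gibbs measures and the surface tension}
Functions $\chi\in\R^\Lambda$ are extended by zero. Define
\[
\sigma_N(u)=-N^{-3}E\log\int_{\R^\Lambda}\exp\Big(-\sum_{b\in\Lambda^*}V(\nabla\chi(b)+u_b)+\sum_{x\in\Lambda}\zeta(x)\chi(x)\Big)d\chi .
\]
We call the normalized integrand the Gibbs measure in $\Lambda$ with tilt $u$. By the Gibbs variational principle,
\begin{equation}\label{var}
\sigma_N(u)\le E\av{V(\nabla\chi+u)}_\Lambda-(\zeta,\chi)-\h(\chi\,|\,\zeta)
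\end{equation}
for every coupling of a square integrable $\chi$ with a field $\zeta$ on $\Lambda$ of the prescribed law. Equality holds if $\chi$ is sampled from the Gibbs measure.

A law on gradient fields $\eta=\nabla\phi$ is a \emph{gradient Gibbs measure} for $\zeta$ if, for every cube $Q$, its conditional law given $\eta$ outside $Q^*$ is obtained by sampling $\phi$ in $Q$ with density proportional to $e^{-H}$. A measurable family $\mu[\zeta]$ of such measures is \emph{covariant} if $P(d\zeta)\mu[\zeta](d\eta)$ is shift invariant. It is \emph{ergodic} if this joint law is ergodic. It is \emph{tempered with tilt} $u$ if, under the joint law, $\eta(b)$ is square integrable with mean $u_b$.

\subsection{Main result}
\begin{theorem}\label{main}
Let Assumption~\ref{pot} hold and let $\varepsilon>0$.
\begin{enumerate}
\item The limit $\sigma(u)=\lim_N\sigma_N(u)$ exists for every $u\in\R^3$. The function $\sigma$ is $C^1$ and $\nabla\sigma$ is Lipschitz continuous.
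\item The surface tension is strictly convex. More precisely, for all $U,\rho>0$ there is $\kappa>0$, depending only on $U,\rho,\varepsilon,c_\pm,C_g$, such that
\[
\sigma\Big(\frac{u^++u^-}2\Big)\le\frac{\sigma(u^+)+\sigma(u^-)}2-\kappa
\]
whenever $|u^\pm|\le U$ and $|u^+-u^-|\ge\rho$.
\item For every $u\in\R^3$ there is an ergodic covariant gradient Gibbs measure which is tempered with tilt $u$.
\end{enumerate}
\end{theorem}

Since $\sigma$ grows quadratically, $\nabla\sigma$ is a homeomorphism of $\R^3$. The tilt is thus a continuous function of the applied stress.

\begin{remark}
We do not prove the uniform convexity or the uniqueness assumed in \cite{DNV}. Our $\kappa$ tends to zero with $\varepsilon$, so the theorem says nothing about $\varepsilon=0$. In dimension $d$ the gain per scale in the computation of the introduction is $\varepsilon^2/(\lambda r^{d-3})$. This suggests that three is the critical dimension, but we do not prove that the theorem fails for $d\ge4$.
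\end{remark}

\section{Laminates and a change of the field}\label{s3}
Fix $u^\pm$ as in Theorem~\ref{main}(2), and put $\bar u=(u^++u^-)/2$ and $a=u^+-u^-$. After relabelling we may assume $a_1\ge\rho/\sqrt3$. Given $\zeta$, sample $\chi^+$ and $\chi^-$ independently from the Gibbs measures in $\Lambda$ with tilts $u^+$ and $u^-$. Set
\[
\phi^\pm(x)=u^\pm\cdot x+\chi^\pm(x),\qquad Y=\phi^+-\phi^-,\qquad \bar\chi=\tfrac12(\chi^++\chi^-).
\]
We will use the bound $\|\nabla\phi^\pm\|\le C$, which follows from Lemma~\ref{apriori} below. In this section $\zeta$ stands for the restriction of the field to $\Lambda$. The number $\lambda$ is a large power of $4$, and $N$ is a power of $2$ much larger than $\lambda$.

\subsection{The laminate}
Let $\omega$ be uniform on $[0,\lambda)$ and let $\iota$ be a fair sign. Let $\beta=(\beta_j)_{j\in\Z}$ be i.i.d.\ centered random fields on $\Z^3$ with
\begin{equation}\label{beta}
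|\beta_j|\le\lambda/32,\qquad|\nabla\beta_j|\le1,\qquad E|\nabla\beta_j(b)|^2\le\gamma\quad\text{for all }b.
\end{equation}
The variables $\omega,\iota,\beta$ are independent of each other and of $(\zeta,\chi^\pm)$. Put
\[
z_j(x)=\omega+j\lambda+\beta_j(x),\qquad Z(x)=\{z_j(x):j\in\Z\},
\]
and, for $x\in\Lambda$,
\[
\Psi(x)=\tfrac12\dist(Y(x),Z(x)),\qquad\chi(x)=\bar\chi(x)+\iota\Psi(x).
\]
Locally, $\bar u\cdot x+\chi(x)$ equals $\phi^+\mp z_j/2$ or $\phi^-\pm z_j/2$, up to the choice of signs, which is determined by $\iota$ and the layer. Changing $\iota$ exchanges the two phases. Let
\[
\mathcal F=E\av{V(\nabla\chi+\bar u)}_\Lambda-(\zeta,\chi)-\h(\chi\,|\,\zeta,\omega,\beta,\iota).
\]

\begin{prop}\label{lam}
We have
\[
\mathcal F\le\tfrac12\big(\sigma_N(u^+)+\sigma_N(u^-)\big)+C(\lambda^{-1}+\gamma)+C\lambda^2N^{-1/2}.
\]
\end{prop}

\begin{proof}
Since $\iota$ is independent, $(\zeta,\chi)=(\zeta,\bar\chi)$. We compare the energies and the entropies separately.

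The \emph{break points} at $x$ are the points $z_j(x)$ and the midpoints of consecutive ones. They are at least $\lambda/4$ apart, and each moves by at most $1$ when $x$ is replaced by a neighbor. As $\omega$ is uniform, a given number is within distance $y$ of a break point with probability at most $Cy/\lambda$.

\emph{Energy.} Let $b=(x,x')$ have both endpoints in $\Lambda$. Write $\eta^\pm=\nabla\phi^\pm(b)$, $\bar\eta=(\eta^++\eta^-)/2$ and $\delta=\eta^+-\eta^-$. Then $\nabla\Psi(b)=\alpha\delta/2+\varrho$, where $|\alpha|\le1$ and
\begin{align*}
\alpha\delta&=\dist(Y(x'),Z(x))-\dist(Y(x),Z(x)),\\
2\varrho&=\dist(Y(x'),Z(x'))-\dist(Y(x'),Z(x)).
\end{align*}
Only two indices $j$, determined by $(Y,\omega)$, can realize the distances in the second line. Hence $E\varrho^2\le C\gamma$. By Taylor's formula, the average over $\iota$ of $V(\bar\eta+\iota\nabla\Psi(b))$ is at most
\begin{equation}\label{taylor}
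\tfrac12\big[V(\bar\eta+\alpha\delta/2)+V(\bar\eta-\alpha\delta/2)\big]+\varrho\,\Gamma(\alpha)+C\varrho^2,
\end{equation}
where $\Gamma(\alpha)=\frac12[V'(\bar\eta+\alpha\delta/2)-V'(\bar\eta-\alpha\delta/2)]$. Note that $|\Gamma(\alpha)|\le C|\delta|$.

Let $\mathcal E$ be the event that $Y(x')$ is within $|\delta|+2$ of a break point at $x$. Its conditional probability given $\phi^\pm$ is at most $C(1+|\delta|)/\lambda$. Let $j_*$ be the index of the point of $Z(x)$ nearest to $Y(x')$. Outside $\mathcal E$ we have $\alpha=\pm1$ and $\varrho=-\frac12\alpha\nabla\beta_{j_*}(b)$. Since $V_0$ is convex and $g$ is Lipschitz, \eqref{taylor} is therefore at most
\[
\tfrac12\big[V(\eta^+)+V(\eta^-)\big]-\tfrac12\Gamma(1)\nabla\beta_{j_*}(b)+C|\delta|1_{\mathcal E}+C\varrho^2 .
\]
The set of numbers whose nearest point is $z_j(x)$ has length $\lambda+\frac12(\beta_{j+1}(x)-\beta_{j-1}(x))$. Averaging over $\omega$ and using that the $\beta_j$ are i.i.d.\ and centered, we get
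\[
E[\nabla\beta_{j_*}(b)\,|\,\phi^\pm]=\lambda^{-1}E\Big[\nabla\beta_0(b)\Big(\lambda+\frac{\beta_1(x)-\beta_{-1}(x)}2\Big)\Big]=0 .
\]
The expected excess energy of $b$ is thus at most $C(1+E\delta^2)/\lambda+C\gamma$. On the $O(N^2)$ boundary bonds the excess is at most $C\lambda(\lambda+|\eta^+|+|\eta^-|)$. By Schwarz's inequality they contribute at most $C\lambda^2N^{-1/2}$ per site.

\emph{Entropy.} Let $\chi_\pm=\bar\chi\pm\Psi$ and $\mathcal Z=(\zeta,\omega,\beta)$. Let $n(x)\in\Z$ label the interval between consecutive break points that contains $Y(x)$. For fixed $\mathcal Z$ and $n$, the map $(\chi^+,\chi^-)\mapsto(\chi_+,\chi_-)$ is affine and preserves volume. Consequently
\begin{align*}
\h(\chi^+|\zeta)+\h(\chi^-|\zeta)&=\h(\chi_+,\chi_-|\mathcal Z)+N^{-3}\mathrm H(n\,|\,\chi_+,\chi_-,\mathcal Z)\\
&\le2\h(\chi\,|\,\mathcal Z,\iota)+N^{-3}\mathrm H(n\,|\,\Psi,\mathcal Z),
\end{align*}
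where $\mathrm H$ is the Shannon entropy.

We encode $n$ along each line in direction $e_1$, starting outside $\Lambda$ where $Y$ is deterministic. Once $n(x)$ is known, so is $Y(x)$, and so is its distance $y$ to the break points at $x$. Encode $k=n(x+e_1)-n(x)$ with the probability distribution
\[
q(k)=e^{-y-2|k|}\quad(k\ne0),\qquad q(0)=1-\sum_{k\neq0}q(k).
\]
Then $-\log q(0)\le e^{-y}$, and $Ee^{-y}\le C/\lambda$. If $k\ne0$, then $y\le|\delta|+1$ and $-\log q(k)\le C(1+|\delta|)$, where $\delta=Y(x+e_1)-Y(x)$. This case has conditional probability at most $C(1+|\delta|)/\lambda$. Hence $\mathrm H(n\,|\,\Psi,\mathcal Z)\le CN^3/\lambda$, and equality in \eqref{var} for $\chi^\pm$ finishes the proof.
\end{proof}

\subsection{Changing the field}
Let $\Pi$ be an orthogonal projection of $\R^\Lambda$, and put
\[
\Theta=\Pi\Psi,\qquad F=\Pi\bar\chi,\qquad X_{-1}=(1-\Pi)\zeta .
\]
Note that $\|\Theta\|\le\lambda$. A \emph{refinement} of a random variable $X$ is a pair $(X,X')$ such that the conditional law of $X'$, given all variables introduced before it, depends only on $(X,\Theta)$. The \emph{distortion} of $X$ is
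\[
D(X)=\|\Theta-E[\Theta|X]\|^2 .
\]

We describe $\Theta$ with increasing precision. Let $L=2\log_2\lambda$ and $t_i=2^i\lambda^{-6}$, so that $t_L=\lambda^{-4}$. For $i=0,\dots,L$, let $X_i$ be a refinement of $X_{i-1}$ which minimizes
\[
t_iD(X_i)+\I(\Theta;X_i\,|\,X_{i-1}).
\]
Strictly speaking, we take a minimizer up to an arbitrarily small error. For fixed $N$ and $\lambda$, the additive errors that this causes below vanish with it, and we omit them.

Put $D_i=D(X_i)$ and $d_i=D_{i-1}-D_i\ge0$. Comparing $X_i$ with the trivial refinement, and with any further refinement $X$ of $X_i$, gives
\begin{gather}
\I(\Theta;X_i\,|\,X_{i-1})\le t_id_i,\label{opt1}\\
t_i\big(D_i-D(X)\big)\le\I(\Theta;X\,|\,X_i).\label{opt2}
\end{gather}

\begin{theorem}\label{change}
Let
\[
G_i=\frac{\sqrt{t_i}\,d_i^{3/2}}{4(\sqrt{D_{i-1}}+\|F\|)},
\]
with $G_i=0$ if $d_i=0$. There are $p_0,\dots,p_L\ge0$ with $\sum_ip_i^2\le\|F\|^2$ such that, for every $0\le m\le L$,
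\[
\sigma_N(\bar u)\le\mathcal F+\lambda^{-2}-\varepsilon\Delta_m,\qquad
\Delta_m:=\sum_{i=1}^mG_i-\sum_{i=0}^m\sqrt{2t_id_i}\,p_i .
\]
\end{theorem}

The proof is independent of the rest of the argument, and we give it in Section~\ref{s5}.

\subsection{The information content of the laminate}
We now choose $\Pi$ and $\beta$. For a power $R$ of $2$, cut each line of $\Lambda$ in direction $e_1$ into dyadic segments of $R$ sites. Let $\Pi_R$ subtract from a function its best affine approximation on each segment. We take $\Pi=\Pi_{K\lambda}$, where $K$ is a fixed power of $2$ with $K\ge48\sqrt3/\rho$.

Let $J\ge1$ be an integer, let $\theta\le1$ be a power of $2$, and put
\[
A_k=2^{-k-5}\lambda,\qquad r_k=A_k\sqrt\lambda/\theta,\qquad 1\le k\le J .
\]
For each $k$, tile $\Z^3$ by cubes $Q$ of side $r_k$. The position of the tiling is deterministic and is chosen in the proof below. Let $\varphi_Q:\Z^3\to[0,1]$ vanish outside $Q$, equal $1$ on a central cube $Q'$ of side $r_k/2+1$, and satisfy $|\nabla\varphi_Q|\le C/r_k$. With independent fair signs $\tau_{j,Q}$, set
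\[
\beta_j=\sum_{k=1}^JA_k\sum_{Q\text{ of side }r_k}\tau_{j,Q}\,\varphi_Q .
\]
For $\lambda$ large in terms of $J$ and $\theta$, condition \eqref{beta} holds with
\begin{equation}\label{gamma}
\gamma=CJ\theta^2/\lambda .
\end{equation}

\begin{prop}\label{info}
There is $c_1>0$, independent of $J$ and $\theta$, with the following property. Let $\lambda$ be large in terms of $J,\theta$, and let $N$ be large in terms of $\lambda$. Then, for $1\le k\le J$ and every refinement $X$ of $X_{-1}$,
\[
D(X)<c_1A_k^2\quad\Longrightarrow\quad\I(\Theta;X\,|\,X_{-1})\ge\frac{c_1}{\lambda r_k^2}.
\]
Moreover, $D_L\le C\lambda^{7/4}\log\lambda$.
\end{prop}

\begin{proof}
Fix $k$, and write $A=A_k$, $r=r_k$, $l=r/2$. We construct many disjointly supported test functions, each of which reads one sign $\tau_{j,Q}$ from $\Theta$.

A \emph{column} is a set $\{x+ne_1:0\le n\le l\}\subset\Lambda$. Call it \emph{good} if
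\[
Y(x+le_1)-Y(x)\ge a_1l/2\qquad\text{and}\qquad\sum|\nabla Y|^2\le M_1l,
\]
where the sum runs over its bonds. For a uniformly chosen column, the mean slope of $Y$ tends to $a_1$ as $N\to\infty$, and the mean energy per bond is bounded. By the Paley--Zygmund and Markov inequalities, for a suitable constant $M_1$ the column is good with probability at least $c$. Averaging over the $r^3$ positions of the tiling, we find one for which the expected number of good columns contained in the central cubes $Q'$ is at least $cN^3/r$. We use this position.

Consider such a column and interpolate $Y$ linearly on it. At least $a_1l/(3\lambda)$ of the windows $\omega+j\lambda+[-\lambda/2,\lambda/2]$ lie between the initial and final values of $Y$. For each of them, let $I_j$ be the interval that ends at the first visit of $Y$ to the top of the window and starts at the last previous visit to its bottom. These intervals have disjoint interiors.

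Discard the $j$ with $\int_{I_j}|Y'|^2>M_2\lambda$, where $M_2=12M_1/a_1$. There are at most $a_1l/(12\lambda)$ of them. The remaining intervals have length at least $\lambda/M_2$. Discard also those not contained in the convex hull of one dyadic segment of $K\lambda$ sites. There are at most $2(l/(K\lambda)+1)\le a_1l/(12\lambda)$ of these. At least $cr/\lambda$ indices remain.

For a remaining $j$, Schwarz's inequality shows that $Y$ needs a length of at least $\lambda/(64M_2)$ to cross a band of width $\lambda/8$ inside $I_j$. Hence $I_j$ contains sets $S_+,S_-$, each consisting of $n_0\ge c\lambda$ sites, on which
\[
\pm(Y-\omega-j\lambda)\in[\lambda/8,\lambda/4].
\]
Put $\mathrm{sg}=\pm1$ on $S_\pm$. Let $w$ be $\mathrm{sg}$ minus its best affine approximation on $S_+\cup S_-$, extended by zero. Then $\Pi w=w$ and $w\cdot\mathrm{sg}=|w|^2$, where we use the Euclidean inner product.

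We claim that $|w|^2\ge c\lambda$. If the approximation has slope at most $1/(K\lambda)$ in absolute value, then its mean on $S_+$ or on $S_-$ differs from $\mathrm{sg}$ by at least $1/2$, and $|w|^2\ge n_0/4$. Otherwise its variation on $S_+$ gives $|w|^2\ge n_0(n_0^2-1)/(12K^2\lambda^2)$. This proves the claim.

Let $\mathcal G$ be generated by $\zeta,\chi^\pm,\omega$ and the signs of all scales other than $k$. The functions $w$ are $\mathcal G$-measurable and have disjoint supports. Their expected number is at least $cN^3/\lambda$, and at most $r^2$ of them belong to any one pair $(j,Q)$. On $S_\pm$ we have $\Psi=\pm\frac12(Y-z_j)$ and $\varphi_Q=1$, so that
\[
\Theta\cdot w=\Psi\cdot w=-\tfrac12A|w|^2\tau_{j,Q}+(\text{a $\mathcal G$-measurable term}).
\]
With $\mu_{j,Q}=E[\tau_{j,Q}|X,\mathcal G]$, Bessel's inequality gives
\[
N^3D(X)\ge E\sum_w\frac{\Var(\Theta\cdot w\,|\,X,\mathcal G)}{|w|^2}
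\ge c\lambda A^2\Big(\frac{cN^3}\lambda-r^2\sum_{j,Q}E\mu_{j,Q}^2\Big).
\]
The signs of scale $k$ are independent of each other and of $\mathcal G$. By Pinsker's inequality, superadditivity of information and the definition of a refinement,
\[
N^{-3}\sum_{j,Q}E\mu_{j,Q}^2\le2\,\I\big((\tau_{j,Q});X\,|\,\mathcal G\big)\le2\,\I(\Theta;X\,|\,X_{-1}).
\]
The first assertion follows.

For the second, average $\Psi$ over dyadic cubes of side comparable to $\lambda^{3/4}$ and round the averages to integers. The resulting variable has entropy at most $CN^3\lambda^{-9/4}\log\lambda$. Inside $\Lambda$ we have $|\nabla\Psi|\le|\nabla Y|+1$. By Poincar\'e's inequality, this variable therefore determines $\Psi$, and hence $\Theta$, up to a squared error $C\lambda^{3/2}$. Refine $X_L$ by a conditionally independent copy of it given $(X_L,\Theta)$. Then \eqref{opt2} gives
\[
D_L\le C\lambda^{3/2}+C\lambda^{4-9/4}\log\lambda.\qedhere
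\]
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{s4}
\subsection{A priori bounds and the thermodynamic limit}
The gradient of the Green function of $\Z^3$ is square summable. Hence $\xi=\nabla(-\Delta)^{-1}\zeta$ is a stationary, ergodic, centered Gaussian field on bonds. It satisfies $\sum_b\xi\nabla\chi=\sum_x\zeta\chi$ for finitely supported $\chi$. For a cube $Q$ and $\psi\in\R^{\Z^3}$, put
\[
f_Q(\psi)=-|Q|^{-1}\log\int\exp\Big(-\sum_{b\in Q^*}\big[V(\nabla\phi(b))-\xi(b)\nabla\phi(b)\big]\Big)\prod_{x\in Q}d\phi(x),
\]
where $\phi=\psi$ outside $Q$. With $\psi_u(x)=u\cdot x$ we have $\sigma_N(u)=Ef_\Lambda(\psi_u)$.

\begin{lemma}\label{apriori}
Let $B(\psi)=1+\av{\xi^2}_Q+\av{|\nabla\psi|^2}_Q$. Then
\[
-C(1+\av{\xi^2}_Q)\le f_Q(\psi)\le CB(\psi),
\]
and the mean of $\av{|\nabla\phi|^2}_Q$ under the corresponding Gibbs measure is at most $CB(\psi)$. Moreover,
\begin{equation}\label{lip}
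|f_Q(\psi)-f_Q(\psi')|\le C\av{|\nabla(\psi-\psi')|^2}_Q^{1/2}\big(B(\psi)+B(\psi')\big)^{1/2}.
\end{equation}
The constants do not depend on $\psi$ or $Q$.
\end{lemma}

\begin{proof}
Restricting the integral to $|\phi-\psi|\le1$ gives the upper bound. We have $V(\eta)-\xi\eta\ge\frac{c_-}4\eta^2-C(1+\xi^2)$. Integrating along a spanning forest rooted outside $Q$ then gives the lower bound. It still does so if the integrand is multiplied by $\exp(\frac{c_-}8\sum|\nabla\phi|^2)$, and Jensen's inequality yields the bound on the mean.

Finally, the derivative of $f_Q$ along the segment from $\psi$ to $\psi'$ is the Gibbs mean of $\av{(V'(\nabla\phi)-\xi)\nabla(\psi'-\psi)}_Q$. This gives \eqref{lip}.
\end{proof}

Let $N'\gg N$, and pack $\Lambda_{N'}$ with translates of $\Lambda_N$ separated by single layers of sites. In \eqref{var}, use the Gibbs measure in each translate and independent uniform variables on $[0,1]$ at the other sites. The energy of a bond leaving a translate changes by at most $C(1+|\nabla\phi|)$. Lemma~\ref{apriori} and Schwarz's inequality give
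\[
\sigma_{N'}(u)\le\sigma_N(u)+CN^{-1/2}+CN/N'.
\]
Hence $\sigma_N(u)$ converges.

Since $V''$ is bounded, $\sigma_N(u)-C|u|^2$ is concave for a constant $C$ independent of $N$. The same is then true of $\sigma(u)-C|u|^2$. In particular $\sigma$ is continuous, and (2) implies that it is strictly convex. A convex function with this concavity property has a Lipschitz gradient. So (1) follows from (2).

\subsection{Strict convexity}
Proposition~\ref{lam}, Theorem~\ref{change} and \eqref{gamma} give, for every $m$,
\begin{equation}\label{master}
\sigma_N(\bar u)-\frac{\sigma_N(u^+)+\sigma_N(u^-)}2\le\frac{C_1(1+J\theta^2)}\lambda+\frac{C\lambda^2}{\sqrt N}-\varepsilon\Delta_m .
\end{equation}
Put $T=C_1(1+J\theta^2)+1$. We will fix $\theta$ and $J$, and then find for every large $N$ a value of $\lambda$, bounded uniformly in $N$, and an index $m$ such that
\begin{equation}\label{goal}
\varepsilon\Delta_m\ge T/\lambda .
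\end{equation}
The bound on $\lambda$ will depend only on $U,\rho,\varepsilon,c_\pm,C_g$. Letting $N\to\infty$ in \eqref{master} then proves (2).

We first show that $F$ is small on some scale. Write $s=\|F\|/\lambda$.

\begin{lemma}\label{scale}
For all $\delta>0$ and $j_0\geq1$ there is $j_1$ with the following property. For every large $N$, some $\lambda=4^j$ with $j_0\le j\le j_1$ satisfies $s^2L\le\delta$.
\end{lemma}

\begin{proof}
Expand $\bar\chi(x)-\bar\chi(x-e_1)$ in the Haar basis on each line. Let $q_n$ be the norm $\|\cdot\|$ of its component on the dyadic segments of length $2^n$. Then $\sum_nq_n^2\le C$.

The partial sums of this component vanish at the end of each such segment, so they have norm at most $2^nq_n$. On a segment of length $2^{n'}$, the components with $n>n'$ and the mean contribute an affine function to $\bar\chi$. Therefore
\[
\|\Pi_{2^{n'}}\bar\chi\|\le\sum_{n\le n'}2^nq_n .
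\]
By Young's inequality, $\sum_R\|\Pi_R\bar\chi\|^2/R^2\le C$. The sum of $s^2$ over $j$ is thus bounded by a constant. Since $L=4j$ and $\sum1/j$ diverges, the lemma follows.
\end{proof}

Define $\eta_0$ by $2\eta_0\lambda^2=c_1A_J^2$. It does not depend on $\lambda$. We fix the parameters in the order $\theta,J,i_1,\delta,j_0$, where $i_1$ is an integer, and we take $\lambda$ from Lemma~\ref{scale}. For large $j_0$, Proposition~\ref{info} applies, $L>i_1$, and $D_L\le\eta_0\lambda^2/2$. There are two cases.

\medskip
\emph{Case 1: $D_{i_1}\le\eta_0\lambda^2$.} Here the gain comes from the $J$ scales of $\beta$, and we take $m=i_1$.

Let $i(k)$ be the first $i$ with $D_i<c_1A_k^2$. By Proposition~\ref{info}, $0\le i(k)\le i(J)\le i_1$. By the same proposition and \eqref{opt1},
\[
\sum_{i=0}^{i(k)}t_id_i\ge\frac{c_1}{\lambda r_k^2}.
\]
We have $A_k/(\sqrt\lambda\,r_k)=\theta/\lambda$. Also, $i\le i(k)$ implies $c_1A_k^2\le D_{i-1}$, and the $A_k$ form a geometric sequence. Hence
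\begin{equation}\label{dud}
\frac{\sqrt{c_1}J\theta}\lambda\le\sum_{k=1}^JA_k\sum_{i=0}^{i(k)}\sqrt{t_id_i}\le\frac2{\sqrt{c_1}}\sum_{i=0}^{i(J)}\sqrt{t_i}\,D_{i-1}.
\end{equation}
The term $i=0$ of the last sum is at most $1/\lambda$.

For $1\le i\le i(J)$ we have $D_{i-1}\ge2\eta_0\lambda^2\ge2D_{i_1}$, and so $\sum_{n=i}^{i_1}d_n\ge D_{i-1}/2$. As $\sum_{k\ge0}2^{-k/4}<7$, some $n\in[i,i_1]$ satisfies
\[
d_n\ge2^{-(n-i)/4}D_{i-1}/14 .
\]
If $\delta\le2\eta_0$, then $\|F\|^2\le D_{i-1}$. It follows that
\[
G_n\ge c\,2^{(n-i)/2-3(n-i)/8}\sqrt{t_i}\,D_{i-1}=c\,2^{(n-i)/8}\sqrt{t_i}\,D_{i-1}.
\]
Summing over $i$ gives $\sum_{i=1}^{i(J)}\sqrt{t_i}D_{i-1}\le C\sum_{n=1}^{i_1}G_n$.

For the negative part of $\Delta_{i_1}$, Schwarz's inequality gives
\[
\sum_{i=0}^{i_1}\sqrt{2t_id_i}\,p_i\le\sqrt{2t_{i_1}}\,\lambda\|F\|=2^{(i_1+1)/2}s/\lambda .
\]
This is at most $1/\lambda$ if $\delta$ is small in terms of $i_1$. Together with \eqref{dud}, we obtain
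\[
\Delta_{i_1}\ge(c_2J\theta-C_2)/\lambda,
\]
where $c_2,C_2>0$ do not depend on $\theta,J,i_1$. Now fix $\theta$ with $C_1\theta\le\varepsilon c_2/2$, and then fix $J$ with $\varepsilon c_2J\theta/2\ge C_1+1+\varepsilon C_2$. Then \eqref{goal} holds, whatever the later choice of $i_1$.

\medskip
\emph{Case 2: $D_{i_1}>\eta_0\lambda^2$.} Here the laminate is hard to describe even roughly, and one index gives the whole gain. Put
\[
x_i=d_i/\lambda^2,\qquad y_m=\sum_{i=0}^m2^{-(m-i)/2}\sqrt{x_i}\,p_i/\lambda .
\]
Then $\sum_{i_1<m\le L}x_m\ge\eta_0/2$. By Schwarz's inequality, $\sum_my_m\le4s$. The weights
\[
L^{-1}+2^{-(m-i_1)/4}+y_m/s,\qquad i_1<m\le L,
\]
have sum at most $11$ (the last term is omitted if $s=0$). With $\eta_1=\eta_0/22$, some $m>i_1$ therefore satisfies
\[
x_m\ge\eta_1/L,\qquad x_m\ge\eta_12^{-(m-i_1)/4},\qquad sx_m\ge\eta_1y_m .
\]
The first and third inequalities give $y_m\le\eta_1^{-3/2}s\sqrt L\,x_m^{3/2}$. Since $\sqrt{D_{m-1}}+\|F\|\le2\lambda$ and all $G_i$ are non-negative,
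\[
\Delta_m\ge\sqrt{t_m}\,\lambda^2\Big(\tfrac18x_m^{3/2}-\sqrt2\,y_m\Big)\ge\tfrac1{16}\sqrt{t_m}\,\lambda^2x_m^{3/2},
\]
provided that $\delta$ is small in terms of $\eta_1$. The second inequality now gives
\[
\Delta_m\ge\frac{\eta_1^{3/2}\,2^{m/2-3(m-i_1)/8}}{16\lambda}\ge\frac{\eta_1^{3/2}\,2^{i_1/2}}{16\lambda}.
\]
We fix $i_1$ so large that this implies \eqref{goal}, and then fix $\delta$ and $j_0$. This completes the proof of (1) and (2).

\subsection{Ergodic Gibbs measures}
Fix $u$, and let constants depend on it. Sample $\phi=\psi_u+\chi$ from the Gibbs measure in $\Lambda_N$, and shift $(\zeta,\xi,\nabla\phi)$ by a uniform point of $\Lambda_N$. By Lemma~\ref{apriori}, the resulting laws have a weak limit point $\nu$. It is shift invariant, and $\eta(b)$ is square integrable under $\nu$ with mean $u_b$. It satisfies the DLR equations, because the kernels depend continuously on finitely many variables.

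Let $v\in\R^3$ be the conditional mean of the gradient given the invariant $\sigma$-field of $\nu$. We claim that
\begin{equation}\label{jensen}
\sigma(u)\ge E^\nu[\sigma(v)].
\end{equation}

Let $Q=\Lambda_n$. Take the translates of $Q$ by a shifted copy of $(n+1)\Z^3$ that lie in $\Lambda_N$, and let $\mathcal S$ be the set of the remaining sites of $\Lambda_N$. Condition on the heights in $\mathcal S$. The chain rule for entropy expresses $N^3\sigma_N(u)$ as the sum of three terms:
\begin{itemize}
\item the sum of $n^3Ef_{x+Q}(\phi)$ over the translates;
\item the expected sum of $V(\eta)-\xi\eta$ over the bonds touching no translate;
\item minus the conditional entropy of the heights in $\mathcal S$ given the field.
\end{itemize}
The bonds in the second term contain a spanning forest of $\mathcal S$ rooted outside $\Lambda_N$. The entropy of a single gradient is at most $C+\frac{c_-}8E\eta(b)^2$. So the last two terms together are at least $-C(N^3/n+nN^2)$.

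We average over the shift and let $N\to\infty$. The function $f_Q$ is continuous, and its lower bound in Lemma~\ref{apriori} involves only $\xi$, whose law is fixed. Fatou's lemma gives
\begin{equation}\label{cell}
\sigma(u)\ge\Big(\frac n{n+1}\Big)^3E^\nu[f_Q(\phi)]-C/n .
\end{equation}

Under $\nu$, normalize $\phi(0)=0$. By the mean ergodic theorem, $E^\nu|\phi(x)-v\cdot x|^2=o(|x|^2)$. For $\delta>0$, let $\vartheta:\Z^3\to[0,1]$ equal $1$ outside $Q$, vanish at distance more than $\delta n$ from the complement of $Q$, and satisfy $|\nabla\vartheta|\le C/(\delta n)$. The function $\psi=\psi_v+\vartheta(\phi-\psi_v)$ satisfies $f_Q(\psi)=f_Q(\phi)$ and
\[
\limsup_{n\to\infty}E^\nu\av{|\nabla(\psi-\psi_v)|^2}_Q\le C\delta .
\]
By \eqref{lip}, and since $\delta$ is arbitrary, $E^\nu|f_Q(\phi)-f_Q(\psi_v)|\to0$.

For a deterministic $v'$, the variable $f_Q(\psi_{v'})$ is the sum of $-\av{\xi\nabla\psi_{v'}}_Q$, which tends to zero, and the normalized free energy whose mean is $\sigma_n(v')$. The derivative of the latter in $\zeta(x)$ is $-n^{-3}$ times the Gibbs mean of $\chi(x)$. The Gaussian and Dirichlet Poincar\'e inequalities and Lemma~\ref{apriori} show that its variance is $O(1/n)$. Thus $f_Q(\psi_{v'})\to\sigma(v')$ in probability. By \eqref{lip}, the convergence is uniform for $v'$ in compact sets. It therefore holds for the random tilt $v$, and Fatou's lemma in \eqref{cell} gives \eqref{jensen}.

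Since $E^\nu v=u$ and $\sigma$ is strictly convex, \eqref{jensen} forces $v=u$ almost surely. So almost every ergodic component of $\nu$ is tempered with tilt $u$. Its $\zeta$-marginal is $P$, because $P$ is ergodic. It satisfies the DLR equations, because invariant events coincide almost surely with events depending only on the variables outside any given cube, see \cite[Chapter~14]{G}. Conditioning such a component on $\zeta$ proves (3).\qed

\section{Proof of Theorem~\ref{change}}\label{s5}
We construct a field $\zeta^*$ with the same law as $\zeta$ and apply \eqref{var} to $(\zeta^*,\chi)$. We first remove the dependence of the field on $X_m$. We then correlate it with the successive approximations of $\iota\Theta$.

\subsection{Two facts about Brownian motion}
All Brownian motions are standard, are indexed by $t\in[0,1]$, and take values in the range of $\Pi$. We use two classical results.

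The first is F\"ollmer's entropy formula \cite{Fo}, see also \cite{Le}. Let $X$ be conditionally independent of a Brownian motion $B$ given $B_1$, with $\I(B_1;X)<\infty$, and put
\[
\alpha_t=E\Big[\frac{B_1-B_t}{1-t}\,\Big|\,X,B_{[0,t]}\Big].
\]
Then $B_t-\int_0^t\alpha_{t'}\,dt'$ is a Brownian motion independent of $X$, and
\begin{equation}\label{follmer}
\int_0^1\|\alpha_t\|^2dt=2\,\I(B_1;X).
\end{equation}

The second is the innovation theorem \cite{FKK}. Let $W$ be a Brownian motion independent of $(X,h)$, where $h$ is a square integrable vector, and put $O_t=W_t+th$. Then
\[
O_t-\int_0^tE[h\,|\,X,O_{[0,t']}]\,dt'
\]
is a Brownian motion independent of $X$. We also use the Gaussian channel bound $\I(h;O\,|\,X)\le\frac12\|h\|^2$.

\subsection{Construction of the new field}
\emph{Removing the dependence.} The fields $\Pi\zeta$ and $X_{-1}$ are independent. Using a Brownian bridge independent of all previous variables, let $B$ be a Brownian motion with $B_1=\Pi\zeta/\varepsilon$. Let $\mathcal B^i_t=\sigma(X_i,B_{[0,t]})$, and let $\alpha^i$ be the drift above for $X=X_i$. Then $\alpha^{-1}=0$ and $\alpha^{i-1}_t=E[\alpha^i_t|\mathcal B^{i-1}_t]$. By \eqref{follmer}, the data processing inequality and \eqref{opt1},
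\[
\int_0^1\|\alpha^i_t-\alpha^{i-1}_t\|^2dt=2\,\I(B_1;X_i\,|\,X_{i-1})\le2t_id_i .
\]
Define
\[
p_i^2=\int_0^1\big\|E[F|\mathcal B^i_t]-E[F|\mathcal B^{i-1}_t]\big\|^2dt .
\]
For fixed $t$ these differences are orthogonal. Hence $\sum_ip_i^2\le\|F\|^2$, and
\begin{equation}\label{loss}
\int_0^1|(\alpha^m_t,F)|\,dt\le\sum_{i=0}^m\sqrt{2t_id_i}\,p_i .
\end{equation}
The sign $\iota$ is independent of $(B,X_L,\Theta,F)$. In particular,
\begin{equation}\label{sym}
(\alpha^m_t,\iota\Theta)=0,
\end{equation}
and $W^m_t=B_t-\int_0^t\alpha^m_{t'}dt'$ is a Brownian motion independent of $(X_m,\iota)$.

\emph{Creating the correlation.} For $1\le i\le m$, let $h_i=E[\Theta|X_i]-E[\Theta|X_{i-1}]$, so that $\|h_i\|^2=(h_i,\Theta)=d_i$. Let
\[
\kappa_i=\frac{\sqrt{d_i}}{2(\sqrt{D_{i-1}}+\|F\|)},\qquad \gamma_i=\kappa_i\sqrt{t_i},
\]
with $\kappa_i=0$ if $d_i=0$. For $i=m,m-1,\dots,1$, in this order, define
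\begin{gather*}
O^i_t=W^i_t+t\iota\gamma_ih_i,\qquad \hat h_i(t)=E\big[h_i\,|\,X_{i-1},\iota,O^i_{[0,t]}\big],\\
W^{i-1}_t=W^i_t+\iota\gamma_i\int_0^t\big(h_i-\hat h_i(t')\big)\,dt' .
\end{gather*}
By the innovation theorem and induction, $W^{i-1}$ is a Brownian motion independent of $(X_{i-1},\iota)$. Therefore
\[
\zeta^*=(1-\Pi)\zeta+\varepsilon W^0_1
\]
has exactly the law of $\zeta$.

\subsection{The free energy in the new field}
We first show that
\begin{equation}\label{filter}
\|\hat h_i(t)\|^2\le\kappa_i^2d_i .
\end{equation}
The left side depends only on the joint law of $(X_i,\iota O^i)$. This law is unchanged if $\iota W^i$ is replaced by a Brownian motion independent of all other variables. After this replacement, $X=(X_{i-1},\iota O^i_{[0,t]})$ has the same joint law with $\Theta$ as a refinement of $X_{i-1}$, and
\[
D_{i-1}-D(X)=\|\hat h_i(t)\|^2,\qquad\I(\Theta;X\,|\,X_{i-1})\le\tfrac12\gamma_i^2d_i .
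\]
Since $t_i=2t_{i-1}$, inequality \eqref{opt2} for the index $i-1$ gives \eqref{filter}.

We return to the original coupling. The difference
\[
\frac{\zeta^*-\zeta}\varepsilon=-\int_0^1\alpha^m_t\,dt+\iota\sum_{i=1}^m\gamma_i\int_0^1\big(h_i-\hat h_i(t)\big)\,dt
\]
lies in the range of $\Pi$, and $\Pi\chi=F+\iota\Theta$. We have $(h_i,\iota F)=0$ and $E[\hat h_i(t)|X_{i-1}]=0$. By \eqref{filter},
\begin{align*}
\gamma_i\big(\iota(h_i-\hat h_i(t)),F+\iota\Theta\big)
&=\gamma_i\Big[d_i-\big(\hat h_i(t),\Theta-E[\Theta|X_{i-1}]+\iota F\big)\Big]\\
&\ge\gamma_i\Big[d_i-\kappa_i\sqrt{d_i}\big(\sqrt{D_{i-1}}+\|F\|\big)\Big]\\
&=\tfrac12\gamma_id_i=G_i .
\end{align*}
Together with \eqref{loss} and \eqref{sym}, this yields
\begin{equation}\label{gain}
(\zeta^*,\chi)\ge(\zeta,\chi)+\varepsilon\Delta_m .
\end{equation}

Finally, $\zeta^*$ is a function of $\zeta$, $X_m$, $\iota$ and the independent bridge. Conditioning decreases entropy, so
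\[
\h(\chi\,|\,\zeta^*)\ge\h(\chi\,|\,\zeta,\omega,\beta,\iota,X_m)\ge\h(\chi\,|\,\zeta,\omega,\beta,\iota)-\I(\Theta;X_m\,|\,X_{-1}).
\]
By \eqref{opt1}, the last term is at most $t_L\|\Theta\|^2\le\lambda^{-2}$. The law of $\chi$, and hence its interaction energy, has not changed. Inserting this bound and \eqref{gain} into \eqref{var} for the pair $(\zeta^*,\chi)$ proves Theorem~\ref{change}.\qed

\end{document}
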